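\documentclass[10pt]{amsart}
\usepackage{amssymb,euscript}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\Aff{{\mathbb A}}
\newcommand\V{{\mathbb V}}
\newcommand\gm{{\mathbf{G_m}}}
\newcommand\dv{{\mathfrak D}}
\newcommand\fA{{\mathfrak A}}
\newcommand\D{{\EuScript D}}
\newcommand\bM{{\mathbf M}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
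\newcommand\cM{{\mathcal M}}
\newcommand\cT{{\mathcal T}}
\newcommand\cU{{\mathcal U}}
\newcommand\cZ{{\mathcal Z}}
\renewcommand\phi{\varphi}
\renewcommand\epsilon{\varepsilon}
\DeclareMathOperator\Bun{\mathcal{B}\mathit{un}}
\DeclareMathOperator\Hk{Hk}
\DeclareMathOperator\Gr{Gr}
\DeclareMathOperator\Op{Op}
\DeclareMathOperator\Hitch{Hitch}
\DeclareMathOperator\Qcoh{Qcoh}
\DeclareMathOperator\IndCoh{IndCoh}
\DeclareMathOperator\Nilp{Nilp}
\DeclareMathOperator\Sing{Sing}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Rep{Rep}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\RHom{RHom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\cone{cone}
\DeclareMathOperator\res{res}
\DeclareMathOperator\spec{Spec}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\CT{CT}

\begin{document}

\title[Rank two connections with arbitrary residues]{The Langlands correspondence for rank two connections with arbitrary residues}
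\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{The Langlands duality; Irregular and resonant connections; Parabolic bundles; Singular support.}

\begin{abstract}
We consider rank 2 connections with prescribed polar parts on a curve of any genus. Poles of order at least two must have regular semisimple leading terms, but no genericity is required of the residues, so the connections may be reducible or resonant. We prove that twisted $\D$-modules on the moduli stack of parabolic bundles are equivalent to ind-coherent sheaves with nilpotent singular support on the moduli stack of such connections. The latter category consists of quasi-coherent sheaves, except in the unipotent case. In that case we obtain the de Rham Langlands correspondence for $GL(2)$ with Iwahori ramification.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective curve. The categorical Langlands correspondence for $GL(2)$ compares $O$-modules on the moduli stack of rank two connections on $X$ with $\D$-modules on the moduli stack of rank two bundles. Without ramification it is now a theorem for all reductive groups~\cite{GLC}; the appropriate $O$-modules are the ind-coherent sheaves with nilpotent singular support of~\cite{AG}. If the connections have poles, the bundles acquire level structures, and much less is known.

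The case of four simple poles on $\PP^1$ was settled by Arinkin~\cite{Ar}. Arinkin and Fedorov~\cite{AF} allowed irregular poles, still with a polar divisor of degree four on $\PP^1$. They impose two conditions on the residues: no sum of exponents, one from each pole, is an integer, and simple poles are non-resonant. These conditions make every connection irreducible and the moduli stack smooth. They also confine the $\D$-modules to a quasi-compact part of each component of the stack of bundles.

Here we drop both conditions, and we allow any genus $g$ and any nonzero polar divisor $\dv$ with $2g-2+\deg\dv>0$ (Theorem~\ref{Langlands}). We also determine exactly when the correspondence holds in the form given in~\cite{AF}, that is, with quasi-coherent sheaves (Theorem~\ref{MainTh}). It does so as soon as one pole is irregular. It fails only when the local monodromies are unipotent up to a common rank one twist.

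Let us compare this with other work in the ramified setting. Matsubara~\cite{Ma} proved part of the orthogonality relations for five generic simple poles on $\PP^1$. Rains~\cite{Ra} extended the four point equivalence to difference equations. Nadler and Yun~\cite{NY} proved the Betti correspondence in rank two for three unipotent points on $\PP^1$. For tame ramification and any group, F{\ae}rgeman~\cite{Fa} constructed the spectral action and eigensheaves for irreducible local systems. Nam~\cite{Nam} established local equivalences aimed at the global de Rham conjecture with Iwahori level. The unipotent case of Theorem~\ref{Langlands} is the equivalence predicted by that conjecture for $GL(2)$.

The overall strategy, which plays opers against Whittaker coefficients, comes from Gaitsgory's outline~\cite{Ga}. The appearance of opers as Hecke eigenvalues is due to Beilinson and Drinfeld~\cite{BD}; see~\cite{FG} for apparent singularities. The Whittaker expansion goes back to~\cite{Dr,La}, and parabolic torsion sheaves were used in this context by Heinloth~\cite{He}. Our sheaves $J_\pm$ are versions of the Wakimoto sheaves of~\cite{AB}, and the algebra $\cB$ is a matrix version of an algebra from~\cite{AF}. Section~\ref{ORTH} is a Rankin--Selberg calculation in the spirit of Lysenko~\cite{Ly}. The main new points are a construction of commuting Hecke functors across the poles that works for all residues, and an estimate of constant terms that makes the Rankin--Selberg calculation work at reducible connections.

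\begin{remark*}
We do not treat higher rank, irregular poles whose leading term has a multiple eigenvalue, or divisors of degree at most two on $\PP^1$.
\end{remark*}

\subsection{Conventions}
Categories of $O$-modules and $\D$-modules are unbounded derived DG categories, and functors are derived. We pull $\D$-modules back by $f^!$ and push them forward by $f_*$; the functors $f^*$ and $f_!$ are applied to complexes with holonomic cohomology. We write $\ind$ for induction from $O$-modules to $\D$-modules.

Geometric points are defined over algebraically closed fields $\kappa\supset\C$. All constructions commute with extension of scalars, which we perform without comment. We often use the fact that a complex on a scheme of finite type (or on a quasi-smooth derived scheme) vanishes if its fibers at all geometric points do.

\section{Main Results}

Let $X$ be connected of genus $g$, and let $\dv=\sum_{i=1}^rn_ix_i$ with $r\ge1$, $n_i>0$, and $2g-2+\deg\dv>0$. Set $X^\circ:=X-\dv$ and $\Omega:=\Omega_X$, and fix $x_0\in X^\circ$. When working near one point $x_i$, we drop the index $i$ and denote a local coordinate by $z$.

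A \emph{parabolic bundle} is a rank 2 bundle $L$ with a line subbundle $\eta\subset L|_\dv$. Let $L_\eta\subset L$ be the preimage of $\eta$, and let $\mu_i$ be the fiber of $L/L_\eta$ at $x_i$.

\subsection{Moduli stacks}\label{MODST}
Fix polar parts $\alpha^\pm=(\alpha_i^\pm)\in\Omega(\dv)/\Omega$ such that
\begin{enumerate}
\item[(a)] if $n_i\ge2$, then $\alpha_i^+-\alpha_i^-$ has a pole of order exactly $n_i$;
\item[(b)] $d:=-\sum_i\res(\alpha_i^++\alpha_i^-)$ is an integer.
\end{enumerate}
Let $\cM$ be the classical stack of triples $(E,\eta,\nabla)$, where $(E,\eta)$ is a parabolic bundle and $\nabla:E\to E\otimes\Omega(\dv)$ is a connection whose polar part acts by $\alpha^+$ on $\eta$ and by $\alpha^-$ on $(E|_\dv)/\eta$. Condition (b) is necessary for $\cM$ to be non-empty. Denote the universal connection by $\xi$.

\begin{Proposition}\label{StackProp}
The stack $\cM$ is a quasi-compact locally complete intersection of dimension $8g-7+2\deg\dv$.
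\end{Proposition}

By Serre duality, the stack of singularities $\Sing(\cM)$ of~\cite{AG} classifies points of $\cM$ with a traceless endomorphism. Let $\Nilp\subset\Sing(\cM)$ be the locus where the endomorphism is nilpotent.

\begin{Definition}
We call $\alpha$ \emph{unipotent} if $\alpha_i^+-\alpha_i^-\in\Z\,dz/z$ for all $i$ and $\sum_i\res\alpha_i^+\in\Z$. This forces $\dv$ to be reduced.
\end{Definition}

\subsection{Twisted differential operators}
Let $\Bun$ be the stack of parabolic bundles of all degrees modulo scalar automorphisms. Equivalently, it classifies parabolic bundles with a trivialization of $\mu_1$. It is smooth of dimension $4g-3+\deg\dv$. As in~\cite[Section~2.4]{AF}, $\eta$ and $L/L_\eta$ define $\C[\dv]^\times$-torsors on $\Bun$, and together with $\alpha^+$ and $\alpha^-$ these define a TDO ring $\D_\alpha$. Let $\cA$ be the category of $\D_\alpha$-modules on $\Bun$. (Dividing by scalars corresponds to taking $\cM$ classical rather than derived.)

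\subsection{The Langlands Correspondence}
In Section~\ref{WHIT} we define the Whittaker functional $w$ on $\cA$. We call $F\in\cA$ \emph{degenerate} if $w$ kills all its Hecke translates.

\begin{Theorem}\label{MainTh}
There is a functor $\Phi:\cA\to\Qcoh(\cM)$ that takes the Hecke functor to the tensor product with $\xi$, satisfies $R\Gamma\circ\Phi=w$, and has the following properties.
\begin{enumerate}
\item[(a)] It identifies $\Qcoh(\cM)$ with the quotient of $\cA$ by the degenerate objects.
\item[(b)] It is an equivalence if and only if $\alpha$ is not unipotent.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[The Langlands Correspondence]\label{Langlands}
For every $\alpha$, the functor $\Phi$ lifts to an equivalence
\[
\cA\simeq\IndCoh_{\Nilp}(\cM)
\]
compatible with Hecke functors.
\end{Theorem}

\begin{Remark}
Compatibility with Hecke functors implies that the component of $\Bun$ of degree $d^\vee$ corresponds to the sheaves on which scalar automorphisms act with weight $\mathrm{const}-d^\vee$. For $X=\PP^1$, $\deg\dv=4$, and generic residues, we get the unbounded form of~\cite[Theorem~3]{AF}, with no parity condition on $d$ or $d^\vee$.
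\end{Remark}

\subsection{The plan of proof}
In Section~\ref{HECKE} we show that the Hecke functors, extended across $\dv$, give an action of a symmetric monoidal category $\cU$ on $\cA$. In Section~\ref{OPERS} we show that certain induced $\D$-modules are Hecke eigensheaves. In Section~\ref{SPECTRAL} we deduce that the quotient of $\cA$ by the degenerate objects is the category of modules over an algebra $\fA$ on a derived version of $\cM$. We prove that $\fA=O_\cM$ in Section~\ref{ORTH}, and treat the unipotent case in Section~\ref{UNIP}.

\section{Properties of $\cM$}

\subsection{Dimensions}
A point of $T^*\Bun$ is a Higgs field $\phi:L\to L\otimes\Omega(\dv)$ whose polar part vanishes on $\eta$ and on $(L|_\dv)/\eta$. Its characteristic polynomial lies in
\[
\Hitch:=H^0(\Omega)\oplus H^0(\Omega^{\otimes2}(\dv)),\qquad\dim\Hitch=\dim\Bun.
\]

\begin{Lemma}\label{Good}
The locus of nilpotent Higgs fields has dimension $\dim\Bun$, and $\dim T^*\Bun=2\dim\Bun$. In particular, if $V$ is a vector bundle on $\Bun$, then $\ind V$ is concentrated in degree zero and $\gr\ind V=O_{T^*\Bun}\otimes V$.
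\end{Lemma}
\begin{proof}
Let $\phi\ne0$ be nilpotent with kernel $A$, and set $B=L/A$. Let $m_i\le n_i$ be the order of contact of $A$ and $\eta$ at $x_i$, and set $m=\sum m_i$. Then $\phi$ is a section of $A\otimes B^{-1}\otimes\Omega(\sum m_ix_i)$; let $j$ be the degree of this bundle. There are $g-1$ parameters for $B$, $j$ for the divisor of $\phi$, $3g-3+m-j$ for the extension, and $\deg\dv-m$ for $\eta$. After dividing by scalars, the total is $\dim\Bun$.

Scaling contracts $T^*\Bun$ to the zero section, so $\dim T^*\Bun\le\dim\Bun+\dim\Hitch$. This is the expected dimension, so the Koszul complex computing $\gr\ind V$ is a resolution.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{StackProp}]
Connections on a parabolic bundle form a torsor over the sheaf of Higgs fields. In degree $d$ the class of this torsor has zero trace~\cite[Section~4.1]{AF}. Thus $\cM$ is locally a zero locus in a smooth stack, of expected dimension $2\dim\Bun-1$. By Lemma~\ref{Good} its dimension is no larger.

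A line subbundle $A\subset E$ with $\deg A-\deg E/A>2g-2+\deg\dv$ is $\nabla$-invariant, so its degree is one of the numbers $-\sum_i\res\alpha_i^\pm$. Hence $\cM$ is quasi-compact.
\end{proof}

\subsection{A normalization}
Passing from $E$ to $E_\eta$ at $x$ is an isomorphism of moduli stacks that changes $(\alpha^+,\alpha^-)$ to $(\alpha^-+n\,dz/z,\alpha^+)$. If $\alpha^+\ne\alpha^-$, we may also interchange the eigenlines, and for $n\ge2$ we may make a modification of length one along either of them. Hence $\cM$ depends on $\alpha_i^\pm$ only modulo $\Z\,dz/z$. So does $\cA$, since such shifts twist $\D_\alpha$ by a line bundle. Dualizing connections shows that the overall sign of $\alpha$ is immaterial too. From now on we assume that
\begin{equation}\label{norm}
d=0,\qquad\gamma_i:=\res(\alpha_i^+-\alpha_i^-)\notin\Z_{\le0}\quad\text{whenever }n_i=1.
\end{equation}

\subsection{Connections as modules}
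Put $\nabla^\pm:=\partial_z-\alpha^\pm/dz$ and $\theta:=z^n\nabla^+$. Let $\D^\pm$ be the TDO ring on $X$ that equals $\D_X$ on $X^\circ$ and is generated by $O$ and $\nabla^\pm$ near $\dv$.

Let $\Lambda$ be the order whose modules are pairs $(E_0,E_1)$ with maps $E_0(-\dv)\to E_1\to E_0$ such that both compositions are the canonical ones. A parabolic bundle gives a locally free rank one $\Lambda$-module $(L,L_\eta)$. Let $\cB$ be the sheaf of rings that equals $\mathrm{Mat}_2(\D_X)$ on $X^\circ$ and is generated near $\dv$ by $\Lambda$ and
\[
\tilde\partial=\begin{pmatrix}0&\nabla^+\\ z^n\nabla^-&0\end{pmatrix}.
\]
A point of $\cM$ is the same as a $\cB$-module structure on $(E_0,E_1)=(E,E_\eta)$. Let $\cZ$ be the corresponding open substack of the \emph{derived} stack of $\cB$-modules that are vector bundles on $X$. Its classical truncation is $\cM$.

Set $\Pi=\left(\begin{smallmatrix}0&1\\z^n&0\end{smallmatrix}\right)$. One checks on functions, on the two idempotents, and on $\Pi$ that $\tilde\partial h-\Pi h\Pi^{-1}\tilde\partial\in\Lambda$ for $h\in\Lambda$. So $\cB$ is locally an Ore extension of $\Lambda$, and every point of $\cZ$ has a locally projective resolution of length one over $\cB$. Therefore $\RHom_\cB(E,E)$ is perfect of amplitude $[0,2]$, and $\cZ$ is quasi-smooth.

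For a $\cB$-module $E$ define a complex of $\D^+$-modules by
\[
\bM(E):=\cone(\D^+\otimes\Omega^{-1}\otimes E_1\to\D^+\otimes E_0),\quad
P\otimes\partial_z\otimes v\mapsto P\nabla^+\otimes v-P\otimes\nabla^+v.
\]

\begin{Lemma}\label{MLemma}
If $E$ has no torsion at $\dv$, then $\bM(E)$ is the submodule $\D^+E_0$ of $E_0(\infty\dv)$, and $\bM(E)|_\dv=E_1/E_0(-\dv)$.
\end{Lemma}
\begin{proof}
The order filtration shows that $\bM=\bM(E)$ is a module with a filtration such that $F_0=E_0$ and $F_j/F_{j-1}\simeq E_0/E_1$ for $j\ge1$. Put $F_{-1}=E_1$. For $j\ge0$ the map $z^n:F_{j+1}/F_j\to F_j/F_{j-1}$ is multiplication by $z^n(\alpha^--\alpha^+)/dz-jnz^{n-1}$. This is a unit by (a) and~\eqref{norm}. Thus $z^n:\bM/E_0\to\bM/E_1$ is bijective, which gives both claims.
\end{proof}

For a geometric point $\sigma$ of $\cM$ we write $E_\sigma$ and $\bM_\sigma$ for the corresponding modules.

\begin{Lemma}\label{Isom}
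\begin{enumerate}
\item[(a)] The complex $\RHom_{\D^+}(\bM_\sigma,\bM(\xi))$ on $\cZ$ is perfect of amplitude $[0,2]$ and rank $8-8g-r-2\deg\dv$.
\item[(b)] Let $E$ be a point of $\cM$ over a classical scheme $S$. The maps $\bM_\sigma\otimes O_S\to\bM(E)$ that are invertible at $x_0$ are exactly those induced by isomorphisms $E_\sigma\otimes O_S\to E$.
\item[(c)] If $\sigma$ has a nilpotent endomorphism $\nu\ne0$, then $\alpha$ is unipotent, $\nu$ is unique up to a scalar, $\rho:=\nu(\bM_\sigma)$ is a line bundle on $X$, and $\Hom(\bM_\sigma,\rho)=\kappa\nu$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We use the formal diagonalization at irregular poles, which exists in families.

(a) The complex is bounded above, so we may restrict it to $\cM$. By Lemma~\ref{MLemma}, $\xi(\infty\dv)/\bM(\xi)$ is the sum of the $\delta$-modules at the $x_i$, each tensored with a line bundle on $\cM$. Each of them contributes a perfect complex of rank $-1$.

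The contribution of $\xi(\infty\dv)$ is $R\Gamma_{DR}(X^\circ,E_\sigma^\vee\otimes\xi)$. The polar parts are constant, so it is computed by a subcomplex of forms with bounded poles, and it is perfect. By the index formula its rank is $4(2-2g-r)-2\sum(n_i-1)$. This gives the rank in (a); the amplitude is checked on fibers.

(b) It suffices to show that such a map takes $E_{\sigma,0}$ into $E_0$, because the degrees agree and $\eta$ is determined by $\nabla$. At an irregular pole this follows from diagonalization. At a simple pole, suppose that the image lies in $F_j$ with $j\ge1$. The operator $\theta$ acts on $F_j/F_{j-1}$ by $-\gamma-j$, while its eigenvalues on the fiber of $E_{\sigma,0}$ are $0$ and $-\gamma$. So the image lies in $F_{j-1}$.

(c) By Lemma~\ref{MLemma}, $\bM_\sigma\otimes\kappa[[z]]\simeq\kappa[[z]]\oplus\kappa((z))$ as a $\kappa[[z]]$-module. The divisible line is preserved by every endomorphism, so it is the kernel of $\nu$; it is also killed by any map to a line bundle. This proves the last three claims. Since $\rho$ has polar parts $\alpha^+$, we have $\sum\res\alpha_i^+\in\Z$. Finally, $\det E_\sigma\simeq\rho^{\otimes2}$ on $X^\circ$, whence $\alpha^-\equiv\alpha^+$ modulo $\Z\,dz/z$.
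\end{proof}

\section{Hecke functors}\label{HECKE}

\subsection{Convolution}
Let $\Hk_k$ classify inclusions $L\subset L'$ of parabolic bundles (viewed as $\Lambda$-modules) with $\deg L'=\deg L+k$. Let $\cT_k$ be the open substack of the stack of torsion $\Lambda$-modules formed by the quotients $T=L'/L$. Both stacks are taken modulo scalars. Let $p$, $q$, and $t$ send an inclusion to $L$, $L'$, and $T$. The maps $(p,t)$ and $(q,t)$ are smooth: their fibers are open in $\PP\Ext^1_\Lambda(T,L)$ and $\PP\Hom_\Lambda(L',T)$.

The difference between the twists $q^*\alpha$ and $p^*\alpha$ is defined by the determinants of $\eta\to\eta'$ and $L/L_\eta\to L'/L'_{\eta'}$. These depend only on $T$ and are multiplicative in exact sequences. We obtain TDO rings on the $\cT_k$, trivialized over $X^\circ$. The direct sum $\cH$ of the categories of right modules over them is monoidal under the Hall convolution $*$, and it acts on $\cA$ by $K*F=p_*(q^!F\otimes t^!K)$. We normalize the t-structures so that the pullback from $\cT_k$ to a fiber $\Gr_k$ of $p$ is exact.

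For a line bundle $A$ put $(\tau_AF)(L)=F(L\otimes A)$, and put $\delta_y:=\tau_{O(y)}$.

\subsection{The kernel}\label{KERNEL}
A point of $\cT_1$ consists of lines $T_0$, $T_1$ at a point $z$ and maps $u_-:T_1\to T_0$ and $u_+:T_0\to T_1(\dv)$. Near $x$, the stack $\cT_1$ is the smooth locus of the surface $u_+u_-=z^n$ modulo $\gm$. It contains two copies of $X$: the \emph{plus chart} $u_-\ne0$ and the \emph{minus chart} $u_+\ne0$. They cover $\cT_1$, except for one point over each simple pole. Let $x^\pm$ be the reduced divisors $u_\pm=0$. We fix the sign in the definition of $\D_\alpha$ so that the TDO ring equals $\D^\pm$ on the two charts.

For integers $m=(m_i)$ set $\cK[m]:=\ind O(\sum m_ix_i^-)$, and put
\[
\cK_0:=\cK[0],\qquad\cK_1:=\cK[-n],\qquad\cK:=(\cK_0,\cK_1).
\]
These are submodules of the direct image of $\D_{X^\circ}$. We claim that $\cK$ is stable under left multiplication by $\cB$. This is clear on the charts. If $n=1$, the TDO ring on the plane is generated by $\nabla_\pm=\partial/\partial u_\pm-\res\alpha^\pm/u_\pm$, and $\cK[m]$ pulls back to the torsion-free module
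\[
u_-^{-m}\D\big/(u_+\nabla_+-u_-\nabla_-+\gamma)u_-^{-m}\D.
\]
Here the claim follows from $\nabla^+u_-=\nabla_+$ and $z\nabla^-=u_-\nabla_-$.

Thus $\cK$ defines the \emph{Hecke functor} $H:\cA\to\cA\otimes\cB\text{-mod}$. Its fiber $H_y$ at $y\in X^\circ$ is the usual Hecke functor.

Let $J_+$ be the $*$-extension of the $\delta$-module at $x$ from the plus chart, and $J_-$ the $!$-extension of the $\delta$-module at $x$ from the minus chart. Let $\cK^\pm$ be the $*$-extension of $\D^\pm$ from the corresponding chart.

\begin{Lemma}\label{Wakimoto}
\begin{enumerate}
\item[(a)] The fibers of $\cK_0$ and $\cK_1$ at $x$ are extensions of $J_+$ and $J_-$. Also, $\bM(\cK)=\cK^+$.
\item[(b)] Both $J_+*J_-$ and $J_-*J_+$ equal the kernel of $\delta_x$. If $n\ge2$, the convolution with $J_\pm$ is a Fourier transform between two bundles of affine lines.
\end{enumerate}
\end{Lemma}
\begin{proof}
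(a) The first claim is clear for $n\ge2$. For $n=1$ the formula above shows that $\cK_0/\cK_1$ and $\cK_1/z\cK_0$ are supported on $x^-$ and $x^+$. Written as left modules on these lines, they are $\D/\D(u\partial_u-\gamma+1)$ and $\D/\D(u\partial_u+\gamma)$. By~\eqref{norm} these are $J_-$ and $J_+$.

By Lemma~\ref{MLemma}, the inclusion $\bM(\cK)\subset\cK^+$ is an isomorphism on the fibers at $\dv$, so it is an equality.

(b) Near $x$, a parabolic bundle is a geodesic of length $n$ in the tree of lattices. The correspondence $J_\pm$ removes a vertex at one end and adds a vertex at the other. For $n=1$, up to reversing the edge, we get the $*$- and $!$-intertwining functors on $\PP^1$, which are mutually inverse.

For $n\ge2$ the correspondence is the fiber product of two $\Aff^1$-bundles over the space of geodesics of length $n-1$. The matrices $\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\vz^{n-1}&1\end{smallmatrix}\right)$ provide coordinates $u$, $v$ on their fibers. The commutator of these matrices has diagonal entries $1\mp uvz^{n-1}$ modulo $z^n$. So the two twists are identified by $\exp(\pm cuv)$, where $c\ne0$ is the leading coefficient of $\alpha^+-\alpha^-$. It remains to apply Fourier inversion.
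\end{proof}

\subsection{Commutativity}
\begin{Proposition}\label{Flat}
The $\cB^{\boxtimes k}$-module $\cK^{*k}$ lies in the heart and is flat over $X^k$.
\end{Proposition}
\begin{proof}
Convolution of objects with disjoint supports is an external product, so we may work near a point $(x,\dots,x)$.

\emph{Step 1. All fibers lie in the heart.} For $x\in X^\circ$ this is the exactness of convolution in the Satake category. For $x\in\dv$, Lemma~\ref{Wakimoto} shows that the fiber is an iterated extension of translates of $J_+^{*j}$ and $J_-^{*j}$. These are $*$- and $!$-extensions from an affine space $\Aff^j\subset\Gr_j$, so they lie in the heart.

It remains to show that $\cK^{*k}$ has no cohomology in positive degrees.

\emph{Step 2. Suppose that $x$ is not an irregular pole.} Then the convolution map is proper, so the cohomology modules are coherent over $\D_{\Gr_k}\boxtimes O_{X^k}$. If the top one is in positive degree, all its underived fibers vanish. By generic freeness and Noetherian induction on $X^k$, it is zero.

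\emph{Step 3. Suppose that $n\ge2$.} Then $\cT_1$ is the curve with $x$ doubled. Direct image along $\cT_1\to X$ is exact on twisted $\D$-modules. Indeed, $R^1$ is a common quotient of two torsion modules on which $\theta$ has different generalized eigenvalues. Working on charts in each variable, we see that it suffices to put the holonomic complexes $C=\cK^\pm*\dots*\cK^\pm$ in the heart.

Write $C=C'*\cK^\pm=h_*K$, where $h$ is the convolution map, and use induction on $k$. Let $i$ be the embedding of the divisor $z_k=x$. Off this divisor, $C$ lies in the heart by factorization. Also, $i^!C=C'*J_\pm[-1]$ lies in degree one, since the Fourier transform is exact. So $C$ lies in degrees $0$ and $1$, and $H^1(C)=i_*P$, where $P$ is a quotient of $H^1(i^!C)$.

We have $i^*K=i^!K[2]$, since the last modification varies smoothly with $z_k$. The composition
\[
h_!i^*K\to i^*C\to i^!C[2]=h_*i^!K[2]
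\]
is the canonical isomorphism between the $!$- and $*$-Fourier transforms. Hence $H^{-1}(i^*C)$ surjects onto $P$. But this map factors through $H^{-1}(i^*i_*P[-1])=0$.
\end{proof}

Let $\cU=\bigoplus_k\cU_k$ be the free symmetric monoidal category on the category of right $\cB$-modules. Thus a symmetric monoidal functor from $\cU$ is the same as a $\cB$-module with coefficients in the target. In particular, $\xi$ gives a functor $\cU\to\Qcoh(\cZ)$, $u\mapsto u|_\cZ$.

\begin{Corollary}\label{Action}
The functor $H$ extends to an action of $\cU$ on $\cA$. For $y\in X^\circ$ we have $\bigwedge^3H_y=0$ and $\bigwedge^2H_y=\delta_y$, also as $y$ varies in a family.
\end{Corollary}
\begin{proof}
Over the locus of distinct points, $\cK^{*k}$ is $S_k$-equivariant by factorization. This structure extends to $(X^\circ)^k$, where the convolution map is small. We choose its sign as in the geometric Satake equivalence, which gives the two formulas. The remaining locus has codimension two, so by Proposition~\ref{Flat} the structure extends uniquely to $X^k$.

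The isomorphisms $\cK^{*j}*\cK^{*k}=\cK^{*(j+k)}$ are equivariant, because they are so generically. All these objects lie in the heart, so there are no higher coherences to check. We obtain a monoidal functor $\cU\to\cH$.
\end{proof}

\subsection{The Whittaker functional}\label{WHIT}
For line bundles $A$ and $B$, the space $\Ext^1(B(\dv),A)$ parameterizes extensions $0\to A\to L\to B\to0$ with $\eta$ transversal to $A$. The twist is trivial on it. Put
\[
\epsilon(A,B):=\deg(B\otimes A^{-1}\otimes\Omega(\dv)).
\]
Let $i:\Bun_N\to\Bun$ be the stack of such extensions with $A=O$ and $B=\Omega(\dv)^{-1}$. It is a unipotent gerbe over $H^1(\Omega)=\Aff^1$. Set
\[
w(F):=R\Gamma_{DR}(\Bun_N,i^!F\otimes\exp),
\]
with the cohomological shift for which Proposition~\ref{Cover} holds. This functor commutes with colimits and is corepresented by a compact object $W$, the $!$-image of the inverse exponential module.

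An object $F$ is \emph{degenerate} if $w(\tau_A(u*F))=0$ for all $u\in\cU$ and all $A$. Every $\tau_A$ is a product of functors $\delta_y$ ($y\in X^\circ$) and $\delta_{x_0}^{-1}$, so this property is preserved by extension of scalars.

\section{Opers}\label{OPERS}

\subsection{Induced modules are eigensheaves}
Set
\[
\lambda:=\det R\Gamma(L)^{-1}\otimes\det R\Gamma(L_\eta)^{-1}\otimes\det R\Gamma(\det L).
\]
Let $\Sigma$ be a smooth affine scheme over $\kappa$. Let $y_1,\dots,y_l\in X^\circ(\Sigma)$, where any two points are equal or disjoint. Choose integers $m_i\ge0$ and a divisor $\Delta=\sum\Delta_y\,y$ on $X$. We call the bundle
\[
V=\lambda\otimes\bigotimes_i\mu_i^{-m_i}\otimes\bigotimes_y(\det L_y)^{\Delta_y}\otimes\bigotimes_jL_{y_j}
\]
\emph{admissible} if scalars act on it trivially, so that it lives on $\Bun\times\Sigma$. Put $N:=\ind V$, the induction being along $\Bun$. By Lemma~\ref{Good}, $N$ lies in the heart.

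\begin{Proposition}\label{Eigen}
There are a finitely generated commutative $O(\Sigma)$-algebra $R\subset\End(N)$ and a map $f:\spec R\to\cM$ such that the functor $P\mapsto N\otimes_RP$ from $R$-modules to $\cA$ is $\cU$-linear.
\end{Proposition}
\begin{proof}
\emph{Step 1. A formula for $H(N)$.} Let $\omega_p$ and $\omega_q$ be the relative canonical bundles of $(p,t)$ and $(q,t)$ on $\Hk_1$. Let $\bar p:\Hk_1\to\Bun\times X$ be the projection. Its fiber is the divisor of bidegree $(1,1)$ in $\PP(L_z)\times\PP(L_{\eta,z})$ formed by compatible lines, with the node removed if $z$ is an irregular pole. The adjunction formula gives
\[
\omega_q=T_0^{-1}\otimes T_1^{-1}\otimes\det L'_z=q^*\lambda\otimes p^*\lambda^{-1},\qquad\omega_p\otimes\omega_q=\Omega(\dv).
\]
Also, $q^*\mu_i=p^*\mu_i\otimes t^*O(x_i^-)$.

Let $H[m]$ be the functor with kernel $\cK[m]$; it agrees with $H$ over $X^\circ$. The Spencer resolution along $(q,t)$ gives
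\begin{equation}\label{HN}
H[m](N)=\cone\bigl(\ind\bar p_*(V'\otimes\omega_q^{-1})\to\ind\bar p_*V'\bigr)\otimes\ell,\qquad\ell:=\Omega(\dv+\Delta).
\end{equation}
Here $V'\supset p^*V$ is obtained by replacing each $L_{y_j}$ with $L'_{y_j}$. The inclusion gives a map $e:N\boxtimes\ell\to H[m](N)$. Below we trivialize $\ell$ locally.

\emph{Step 2. Over $X^\circ$.} Use instead the Spencer resolution along $q$, with its order filtration. On $T^*\Bun\times T^*X^\circ$ we get
\begin{equation}\label{grHN}
\gr H(N)=\bar p_*(V'\otimes\mathrm{Kos}).
\end{equation}
Here $\mathrm{Kos}$ is the Koszul complex on $\PP(L_z)$ of the equation $(\phi(z)-\zeta)v=0$, and $\zeta$ is the symbol of $\partial=\partial_z$. Away from the $y_j$, the right hand side is $V\otimes O/(\det(\zeta-\phi))$. So there $(e,\partial e):N\boxtimes O^2\to H(N)$ is an isomorphism, and
\begin{equation}\label{oper}
\partial^2e=\partial e\circ a(z)+e\circ b(z).
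\end{equation}
The endomorphisms $a(z)$ and $b(z)$ of $N$ have orders at most $1$ and $2$, with symbols $\tr\phi(z)$ and $-\det\phi(z)$. If we identify $H(N)/Ne$ with $N$ by~\eqref{HN}, then $\partial e$ becomes multiplication by an invertible function on $X^\circ$ that does not depend on the $y_j$.

The quotient $V'/p^*V$ is killed by $\prod(z-y_j)$. Hence near $y_j$ the cone of $(e,\partial e)$ is killed by a fixed power of $z-y_j$. A $\D_X$-module with this property is zero. So $H(N)$ is a torsion-free module near $y_j$, commensurable with $N\boxtimes O^2$.

\emph{Step 3. At $x\in\dv$.} The fiber of $\cK[m]$ is the direct sum of the modules induced from $O(mx^-)|_{x^+}$ and $O(mx^-)|_{x^-}$. The operator $\theta$ acts on them by $0$ and by a nonzero scalar, which is $-\gamma-m$ if $n=1$. The corresponding summands of the fiber of $H[m](N)$ are given by~\eqref{HN} with $V'$ restricted to $t^{-1}(x^\pm)$. We claim that $e$ maps $N$ isomorphically onto each of them.

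For $n=1$ the fibers of $t^{-1}(x^\pm)\to\Bun$ are projective lines on which $\omega_q^{-1}=O(-1)$, and the claim follows. For $n\ge2$, the proof of Lemma~\ref{Wakimoto}(b) shows that~\eqref{HN} is locally the cone of
\[
N[u]\to N[u],\qquad Pu^j\mapsto P\partial_vu^j\pm cPu^{j+1}.
\]
This map is injective with cokernel $N\cdot1$. Therefore $(e,\theta e)$ is an isomorphism on the fiber at $x$, hence near $x$.

\emph{Step 4. Commutativity.} Let $R$ be the algebra generated by the values of $a$ and $b$. The poles of $a$ and $b$ are bounded, so $R$ is finitely generated.

The isomorphisms of Step~1 are compatible, up to sign, with modifications at distinct points. So $e_2:=H(e(z_2))\circ e(z_1)$ is symmetric up to sign. It satisfies~\eqref{oper} in $z_1$, hence also in $z_2$. Comparing this with the result of applying $H$ to~\eqref{oper}, we get $H(h)\circ e=e\circ h$ for $h=a(z_2)$ and $h=b(z_2)$, and so for all $h\in R$. Now apply $H(h)$, which commutes with $\partial$, to~\eqref{oper}. We find that $h$ commutes with $a$ and $b$. Thus $R$ is commutative and $e$ is $R$-linear.

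\emph{Step 5. The eigenvalue.} Equation~\eqref{oper} defines a family $E$ of connections over $\spec R$ with $H(N)=N\otimes_RE$ away from $\dv$ and the $y_j$.

Near $y_j$, extend $E$ as the $R\otimes\D_X$-module generated by $e$. It is $O$-coherent by Step~2, since $R$ acts faithfully on $N$. Its Fitting ideals are $\partial$-invariant, so it is locally free. The quotient $H(N)/(N\otimes_RE)$ is a $\D_X$-module killed by a power of $z-y_j$, so it vanishes.

Near $x$, the vectors $e$ and $\theta e$ span a lattice $E[m]$ with $H[m](N)=N\otimes_RE[m]$. Both eigenspaces of $\theta$ on its fiber have rank one, since $e$ is cyclic. For $j>-n$ the lattice $\cK[j-1]$ is the preimage of the kernel of $\theta$ in the fiber of $\cK[j]$. Applying the same modification to $E[m]$, first $m$ and then $m+n$ times, we get lattices $E_0\supset E_1$. They form an $R$-point $f$ of $\cM$ with $H(N)=N\otimes_RE$.

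By iteration, $H^k(N)=N\otimes_RE^{\boxtimes k}$. Generically, $E^{\boxtimes k}$ is generated by $e^{\boxtimes k}$. So by Step~4 these isomorphisms are $S_k$-equivariant, possibly up to the sign character. The sign character is excluded, because $\bigwedge^3H_y=0$ while $\Sym^3E_y\ne0$. All objects lie in the heart, so we get the $\cU$-linear structure.
\end{proof}

\subsection{A smooth cover of $\cM$}
\begin{Proposition}\label{Cover}
There is an admissible $V$ over $\C$ such that $w(N)$ is a free $R$-module of rank one, and $f$ is the classical truncation of a smooth surjection $\tilde f:\widetilde\Op\to\cZ$.
\end{Proposition}
\begin{proof}
\emph{Step 1. The cover.} Take $m_i=0$, $\Delta=-jx_0$ with $j\gg0$, and $l=2j-(2g-2+\deg\dv)$. The weight of $\lambda$ is $2g-2+\deg\dv$, so $V$ is admissible. Let $\Sigma$ be a sufficiently fine finite affine cover of the space of $l$ distinct points of $X^\circ$.

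Let $\widetilde\Op$ classify a point of $\cZ$, a point of $\Sigma$, and a map $s:\ell\to E_0$ whose Wronskian, viewed as a section of $\ell^{-2}\otimes\det E_0\otimes\Omega(\dv)$, has divisor $\sum y_j$. It is \'etale over a vector bundle on $\cZ$. It surjects onto $\cZ$. Indeed, a general $s$ is not an eigenvector of the leading term at any $x_i$, and a multiple zero of the Wronskian is a condition of codimension two on the $2$-jet of $s$.

The truncation $\Op$ is an affine scheme. It classifies equations $\partial^2=a\partial+b$ with the following properties. At $x_i$, the functions $z^na$ and $z^{2n}b$ are regular and have prescribed values modulo $z^n$. At $y_j$,
\[
a=\frac1{z-y_j}+a_j+\dots,\qquad b=\frac{-p_j}{z-y_j}+b_j+\dots,\qquad p_j^2=a_jp_j+b_j.
\]
Give $a$, $p_j$, and $b$ the degrees $1$, $1$, and $2$. Then $\gr O(\Op)$ is a quotient of
\[
G:=O(\Hitch\times\Sigma)[p_1,\dots,p_l]\big/\bigl(\det(p_j-\phi(y_j))\bigr)_j.
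\]

\emph{Step 2. The operators $p_j$.} The quotients $L'_{y_j}/L_{y_j}$ and $L_{y_j}(y_j)/L'_{y_j}$ are the sheaves $O(-1)$ and $O(1)$ on the projective line $z=y_j$. So~\eqref{HN} gives $H(N)/Ne=N\boxtimes\ell\otimes\Omega^{-1}(\sum y_j)$ over $X^\circ$. Thus near $y_j$
\[
\partial e=e\circ p_j+(z-y_j)e',
\]
where $(e,e')$ is a basis of $H(N)$ and $p_j\in\End(N)$ has order at most one. Differentiating, we see that $p_j=-\res_{y_j}b\in R$. Hence $(E,e)$ is a point of $\Op$, and $R$ is a quotient of $O(\Op)$.

Where $\phi(y_j)$ is not scalar, \eqref{grHN} is the restriction of $V'$ to the spectral curve. There the image of $\zeta-\tr\phi+\phi$ is the line along which $L$ is modified. So this operator maps $L_{y_j}$ into $(z-y_j)L'_{y_j}$. Therefore, on this locus, the symbol of $p_j$ is $\tr\phi(y_j)-\phi(y_j)$ acting on the factor $L_{y_j}$.

\emph{Step 3. The Whittaker functional.} Scaling the quotient $B$ gives an action of $\gm$ on $\Bun_N$. Normalize it so that the coordinate $u$ on $\Aff^1$ has weight one. Filter the complex $w(N)$ by the sum of the order and the weight (the Kazhdan filtration).

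The tangent complex of $\Bun$ has weights $-1$, $0$, and $1$ along $\Bun_N$. The functions and the group cochains on $\Bun_N$ have non-negative weights. So the filtration is bounded below. Since $\partial_u$ has degree zero, the exponential twist survives in the associated graded complex. Hence $\gr w(N)$ is the cohomology of $V$ on the stack of Higgs fields over $\Bun_N$ whose component $A\to B\otimes\Omega(\dv)$ equals $1$.

Locally on $X$, a unique unipotent gauge transformation brings such a field to companion form. So this stack is the Hitchin section, and $\gr w(N)=\Gamma(\Hitch\times\Sigma,V)$. On the Hitchin section $\phi$ is nowhere scalar and has a cyclic vector. By Step~2, $\gr w(N)$ is free of rank one over $G$. It follows that $\gr O(\Op)=G$ and that $w(N)$ is free of rank one over $O(\Op)$. In particular, $R=O(\Op)$.
\end{proof}

\section{The spectral action}\label{SPECTRAL}

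Let $\bar\cA$ be the quotient of $\cA$ by the degenerate objects. The category $\cU$ acts on it, and the functors $\delta_y$ act invertibly.

\begin{Lemma}\label{Generate}
For every quasi-compact open $U\subset\Bun$, the admissible bundles over all fields $\kappa$ generate $\Qcoh(U)$.
\end{Lemma}
\begin{proof}
We do not divide by scalars, and pass to weight zero at the end. We may assume that $U$ is the preimage of a quasi-compact open substack $U_0$ of the stack of bundles of some fixed degree.

Set $\Gamma_j:=R\Gamma(L(jx_0))$. By the Grassmannian embedding of the Quot scheme, the frames of $\Gamma_j$ and $\Gamma_{j'}$ form a quasi-affine scheme over $U_0$ for $j'\gg j\gg0$. Up to a power of $\det L_{x_0}$, the inverse of $\det\Gamma_j$ is $\det(\Gamma_{-j}[1])$. So $\Qcoh(U_0)$ is generated by tensor products of the complexes $\Gamma_j$ and powers of $\det L_{x_0}$.

Adding a level structure of high order at $x_0$ turns $U_0$ into a quasi-compact algebraic space. Its derived category has a single compact generator~\cite[Tag~09IY]{Stacks}, so it is generated by finitely many of the above products. Therefore $\Qcoh(U_0)$ is generated by products of at most $l_0$ complexes $\Gamma_j$, for some $l_0$, with arbitrary tensor powers of $L_{x_0}$ and $\det L_{x_0}^{-1}$. By d\'evissage on $X^{l_0}$ we may replace the $\Gamma_j$ with fibers $L_y$ at geometric points $y\in X$.

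The stack $U$ is affine over $\prod_i\PP(L_{x_i})$. So we get generators for $U$ by tensoring with the bundles $\bigotimes\mu_i^{-m_i}$, where $m_i\in\{l_0,l_0+1\}$. Each of the at most $l_0$ factors $L_{x_i}$ is an extension of $\mu_i$ by $\mu_i^{-1}\otimes\det L_{x_i}$. The resulting graded pieces are admissible.
\end{proof}

\begin{Corollary}\label{Vanish}
If $u\in\cU$ and $u|_\cZ=0$, then $u$ acts on $\bar\cA$ by zero.
\end{Corollary}
\begin{proof}
Such objects form an ideal. So it suffices to show that $w(\tau_A(u*F))=0$ for $u\in\cU_k$. This functor of $F$ commutes with colimits and depends only on the restriction of $F$ to a quasi-compact open substack. By Proposition~\ref{Eigen} it kills $\ind V$ for every admissible $V$.
\end{proof}

\begin{Proposition}\label{Spectral}
The functor $\cU\to\Qcoh(\cZ)$ is a localization of symmetric monoidal categories, obtained by inverting some objects and killing others. The action of $\cU$ on $\bar\cA$ factors through it.
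\end{Proposition}
\begin{proof}
Choose a finite map $X\to\PP^1$ whose fiber over $\infty$ is reduced and lies in $X^\circ$. Let $\mathcal E\in\cU\otimes\Qcoh(\PP^1)$ be the direct image of the tautological $\cB$-module, and set $V_j:=R\Gamma(\mathcal E(j))\in\cU$. For $j\gg0$, the objects $V_j$, $V_{j+1}$, and $V_{-j}[1]$ become vector bundles on $\cZ$. Denote their ranks by $a$, $a'$, and $b$.

\emph{Step 1.} By Corollary~\ref{Vanish}, $\bigwedge^{a+1}V_j$ and $\bigwedge^{b+1}(V_{-j}[1])$ act by zero. The cone $C$ of $V_{-j}\to V_j$ is an iterated extension of fibers at points of $X^\circ$. Computing $\bigwedge^{a+b}C$ by its two filtrations, we see from Corollary~\ref{Action} that $\bigwedge^aV_j\otimes\bigwedge^b(V_{-j}[1])$ acts as a product of functors $\delta_y$. So $\bigwedge^aV_j$ acts invertibly. The same argument applies to $V_{j+1}$.

By Schur--Weyl duality, $\Rep GL(a)$ is obtained from the free symmetric monoidal category on one object by killing $\bigwedge^{a+1}$ and inverting $\bigwedge^a$. So the action factors through the base change $\cU'$ of $\cU$ to $\Rep(GL(a)\times GL(a'))$. Up to an invertible factor, every compact object of $\cU'$ comes from $\cU$. By Corollary~\ref{Vanish}, it remains to show that $\Qcoh(\cZ)$ is the quotient of $\cU'$ by an ideal generated by compact objects.

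\emph{Step 2.} By Beilinson's theorem, $\Qcoh(\PP^1)$ is the category of representations of the Kronecker quiver. So the analogue of $\cU'$ for $O_{\PP^1}$ in place of $\cB$ is the category of quasi-coherent sheaves on the stack of representations of dimension $(a,a')$. Let $Y$ be its open substack corresponding to vector bundles, and let $\cU''$ be the base change of $\cU'$ to $Y$.

The category $\Qcoh(Y)$ is rigid, and its compact objects give compact generators of $\cU''$. Thus $\cU''$ is the category of modules over a commutative algebra $O'\in\Qcoh(Y)$. This algebra corepresents the $\cB$-module structures on the universal bundle $\mathcal E$.

We claim that $O'$ is connective. The monad on $\Qcoh(\PP^1)$ given by $\cB$ is right t-exact. By the bar resolution, it is a colimit of free monads on right t-exact functors $P$. By Serre duality, maps $P(\mathcal E)\to\mathcal E$ are corepresented by the symmetric algebra of the connective complex $R\Gamma(\PP^1,\mathcal E^\vee\otimes\Omega_{\PP^1}\otimes P(\mathcal E))[1]$. Colimits of connective algebras are connective, which proves the claim.

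So $\spec_YO'$ is a derived stack of $\cB$-modules, and $\cZ$ is a quasi-compact open substack of it. By the Thomason--Neeman localization theorem, both functors $\cU'\to\cU''\to\Qcoh(\cZ)$ are quotients by compactly generated ideals, and so is their composition.
\end{proof}

The object $W$ is compact in $\bar\cA$ and generates it over the rigid category $\Qcoh(\cZ)$. By the Barr--Beck--Lurie theorem, $\bar\cA$ is the category of modules over an associative algebra $\fA\in\Qcoh(\cZ)$. Let $\Phi:\cA\to\Qcoh(\cZ)$ be the resulting functor. Then $\Phi(W)=\fA$, scalars act trivially on $\fA$, and
\begin{equation}\label{Phi}
R\Gamma(\cZ,u|_\cZ\otimes\Phi(F))=w(u*F).
\end{equation}

From now on $N$ and $R$ are as in Proposition~\ref{Cover}. The functor $P\mapsto\Phi(N\otimes_RP)$ is $\Qcoh(\cZ)$-linear, and its composition with $R\Gamma$ is the forgetful functor. By rigidity,
\begin{equation}\label{PhiN}
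\Phi(N\otimes_RP)=f_*P.
\end{equation}
Hence $R$ is a module over $f^*\fA$. Acting on $1$, we get a map of $O_{\widetilde\Op}$-modules
\begin{equation}\label{beta}
\beta:\tilde f^*\fA\to O_{\Op},\qquad\beta(1)=1.
\end{equation}

\section{The orthogonality relation}\label{ORTH}

In this section we show that $\beta$ is an isomorphism. The letter $c$ stands for various constants that do not depend on $k$.

\subsection{The Whittaker expansion}
Fix a line bundle $A$ and an integer $k>2g$. Let $Y$ be the stack of triples $(L,\eta,s)$ such that $s:A\to L$ induces an isomorphism $A|_\dv\to L/L_\eta$, and $\cL:=\det L\otimes A^{-2}\otimes\Omega(\dv)$ has degree $k$. Let $\pi:Y\to\Bun$ be the projection. The twist on $Y$ is pulled back from the Picard stack by means of $\cL$.

Let $Z\subset X^\circ$ be the divisor of zeros of $s$, and set $B:=L/A(Z)$. Then $\epsilon(A(Z),B)=k-2\deg Z$. The vector bundle $\V:=H^1(\cL^{-1}\otimes\Omega)$ on the Picard stack acts on $Y$ by Baer sum. Its orbits are the loci where $Z$ and $B$ are fixed.

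Let $Y^\sharp$ classify points of $Y$ with a nonzero $v\in\V^\vee=H^0(\cL)$; it maps to the symmetric power $X^{(k)}$. The analogous stack $Y_0^\sharp$ for $k=0$ contains $\Bun_N$, twisted by $A$, as the locus $Z=0$. Consider the chains $L_0\subset\dots\subset L_k$ of modifications in the plus chart with $L_0\in Y_0^\sharp$. They form a stack that is smooth over $Y_0^\sharp\times X^k$ and proper over $Y^\sharp$.

Integrating against $\exp$ over the chains with $L_0\in\Bun_N$, and shifting by $[-k]$, we get a functor $\mathsf C$ from $\D$-modules on $Y$ to $S_k$-equivariant $(\D^+)^{\boxtimes k}$-modules. By Lemma~\ref{Wakimoto}(a) and~\eqref{Phi},
\begin{equation}\label{CPhi}
\mathsf C(\pi^!F)=R\Gamma\bigl(\cZ,\Phi(\tau_AF)\otimes\bM(\xi)^{\boxtimes k}\bigr).
\end{equation}

\begin{Lemma}\label{Cauchy}
The functor $\mathsf C$ induces a fully faithful functor on the quotient by the $\V$-invariant objects. Up to a shift, the $S_k$-invariant part of the direct image of $\mathsf C(G)$ to $X^{(k)}$ is the Fourier transform of $G|_{Z=0}$, restricted to $v\ne0$.
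\end{Lemma}
\begin{proof}
The Fourier transform along $\V$ identifies the quotient with the category $\mathcal W$ of modules on $Y^\sharp$ that are $\V$-equivariant against the character $v$. The kernel of $\mathsf C$ has the opposite equivariance, so $\mathsf C$ factors through $\mathcal W$.

There $\mathsf C$ has a left adjoint $\mathsf P$: take the external product with the $!$-extension of $\exp^{-1}$ to $Y_0^\sharp$, pull back along the smooth map, push forward along the proper map, and take $S_k$-coinvariants. Both functors and their adjunction commute with base change on $X^{(k)}$. So it suffices to check that $\mathsf P\mathsf C\to\mathrm{id}$ is an isomorphism over each geometric point $\sum k_yy$ of $X^{(k)}$.

Sending $(L,\eta,s)$ to $A(-\dv)\to L_\eta$ identifies $Y$ with the open part of its unramified analogue where the section does not vanish on $\dv$. This is compatible with the chains. We can therefore use the geometric Casselman--Shalika theorem~\cite{FGV}, which says the following. The unramified category over $\sum k_yy$ is semisimple. Its simple objects $\Psi_Z$, where $2Z\le\sum k_yy$, are clean extensions from the orbits. The object $\Psi_Z$ with $Z=\sum j_yy$ is obtained from the basic object by the Hecke functors of highest weights $(k_y-j_y,j_y)$.

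On our open part, the $\Psi_Z$ with $Z\cap\dv\ne\varnothing$ disappear. By Schur--Weyl duality, $\mathsf P$ takes each irreducible representation of $\prod S_{k_y}$ either to zero or to a simple object, and each simple object occurs exactly once. So the right adjoint of $\mathsf P$ is fully faithful. The trivial representation corresponds to $Z=0$, which gives the last claim.
\end{proof}

\subsection{Constant terms}
Let $\chi$ be a geometric point of $\Op$, with image $\sigma$ in $\cM$. Put $F_\sigma:=N\otimes_R\kappa(\chi)$. This complex lies in non-positive degrees, but it may be unbounded below. Its cohomology modules are coherent and have nilpotent characteristic varieties, so they are holonomic by Lemma~\ref{Good}. By Proposition~\ref{Eigen}, it is a Hecke eigensheaf.

For $\mathcal V=\Ext^1(B(\dv),A)$, set
\[
\CT(A,B):=R\Gamma_c(\mathcal V,F_\sigma)[2\dim\mathcal V],
\]
where we use the $*$-pullback of $F_\sigma$.

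\begin{Lemma}\label{Estimate}
\begin{enumerate}
\item[(a)] As long as $\epsilon(A,B)$ stays above a fixed bound, $\CT(A,B)$ lies in degrees at most $c-\epsilon(A,B)/2$.
\item[(b)] On the part of $Y$ where $\deg B-\deg A>2g-2$, we have $\pi^!F_\sigma=\pi^*F_\sigma[2d_\pi]$, where $d_\pi=\dim Y-\dim\Bun$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) Let $h(\epsilon)$ be the supremum of the degrees occurring in $\CT(A,B)$ with $\epsilon(A,B)=\epsilon$. We have $h(\epsilon)<\infty$, because $\delta_{x_0}F_\sigma\simeq F_\sigma$ and the bundles involved form a bounded family up to twist.

Let $y\in X^\circ$. An upper modification of $L$ at $y$ either enlarges $A$ (one choice) or enlarges $B$ (an affine line of choices). Since $H_yF_\sigma\simeq F_\sigma^{\oplus2}$, for large $\epsilon$ we get an exact triangle
\[
\CT(A,B(y))[-1]\to\CT(A,B)^{\oplus2}\to\CT(A(y),B)[1].
\]
Hence $h(\epsilon+1)\le\max(h(\epsilon),h(\epsilon-1))-1$, and (a) follows.

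(b) Consider the map $Y\times(X^\circ)^g\to\Bun$ given by $L(\sum y_j)$. It is smooth wherever $H^1(B\otimes A^{-1})=0$ and the Abel--Jacobi map is \'etale. By the eigenproperty for $\delta_y$, the $!$- and $*$-pullbacks of $F_\sigma$ are the external products of $\pi^!F_\sigma$ and $\pi^*F_\sigma$ with a rank one connection. It remains to restrict to a general point of $(X^\circ)^g$.
\end{proof}

Let $Q$ be the dual of the complex of Lemma~\ref{Isom}(a), and put $\delta:=\det\xi_{x_0}$.

\begin{Proposition}\label{RS}
For every $j\in\Z$ and all sufficiently large $m$,
\[
\dim H^{-j}(\cZ,\fA\otimes\Sym^{2m}Q\otimes\delta^m)\le\binom{r-1}j.
\]
\end{Proposition}
\begin{proof}
Take $A=O(-mx_0)$ and $k=2m$. Let $F''$ be the $!$-average of $\pi^!F_\sigma$ along $\V$, and consider the triangle $F'\to\pi^!F_\sigma\to F''$. The object $F'$ is left orthogonal to the $\V$-invariant objects. By~\eqref{PhiN} and~\eqref{CPhi}, $\mathsf C(F')=\bM_\sigma^{\boxtimes k}$. So for every $G\in\cA$, Lemma~\ref{Cauchy} gives
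\[
\RHom(\pi_!F',G)=\RHom(\bM_\sigma^{\boxtimes k},\mathsf C\pi^!G)=\RHom_\cZ(\Sym^kQ\otimes\delta^m,\Phi(G)).
\]
Thus $\pi_!F'$ is a free $\fA$-module, and the cohomology in question is that of $w(\pi_!F')$.

Let $U\subset\Bun$ be a connected quasi-compact open substack containing the image of $\Bun_N$. The functor $w$ depends only on the restriction to $U$ and has finite amplitude. For $k\gg0$, the stack $\pi^{-1}(U)$ is an affine bundle over the $\gm^{r-1}$-torsor $\prod\mu_i^\times/\gm$. Since $w(F_\sigma)=\kappa$, we get
\[
\dim H^{-j}w(\pi_!\pi^!F_\sigma)\le\binom{r-1}j.
\]
It remains to show that the $*$-fibers of $\pi_!F''$ over $U$ lie in degrees at most $c-k/2$.

On $\pi^{-1}(U)$ we have $\deg Z\le k/2+c$. So Lemma~\ref{Estimate} applies to all the $\V$-orbits that meet $\pi^{-1}(U)$. The $*$-fiber of $F''$ at a point with $\deg Z=i$ is $\CT(A(Z),B)[2d_\pi]$; it lies in degrees at most $c-k/2+i-2d_\pi$.

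The numbers $h^1(L\otimes A(Z)^{-1})$ are bounded in this range. So in a fiber of $\pi$, the locus $\deg Z=i$ has dimension at most $d_\pi-i+c$. Its cohomology with compact support therefore lies in degrees at most $c-k/2-i$.
\end{proof}

\subsection{Proof of Theorem~\ref{MainTh}(a)}
The derived stack $\spec_\cZ\Sym Q$ classifies maps $\bM_\sigma\to\bM(\xi)$. Let $S$ be its open part where the determinant at $x_0$ is invertible. Then
\[
R\Gamma(S,\fA)=\varinjlim_mR\Gamma(\cZ,\fA\otimes\Sym^{2m}Q\otimes\delta^m),
\]
so by Proposition~\ref{RS}
\begin{equation}\label{bound}
\dim H^{-j}(S,\fA)\le\binom{r-1}j\qquad\text{for all }j\in\Z.
\end{equation}

By Lemma~\ref{Isom}(b), the classical truncation of $S$ is the reduced point $\sigma$. Since $\tilde f$ is smooth, the map $S\to\cZ$ lifts to $\widetilde\Op$ through $\chi$. Put $S':=S\times_\cZ\cM$. The pullback of~\eqref{beta} is an $O(S)$-linear map
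\[
\beta_S:R\Gamma(S,\fA)\to O(S'),\qquad\beta_S(1)=1.
\]

The cotangent complex of $S'$ is an extension of $Q$ by the cotangent complex of $\cM$. The truncation of $S'$ is a reduced point, so the fiber of this complex has cohomology only in degrees $-1$ and $-2$. Denote the dimensions by $h_1$ and $h_2$. By Proposition~\ref{StackProp} and Lemma~\ref{Isom}(a),
\[
h_1-h_2=r-1.
\]
We also have $h_1=\dim H^{-1}O(S')$. The map $O(S)\to O(S')$ is surjective on $H^{-1}$, since $\cM$ is the truncation of $\cZ$. Hence so is $\beta_S$, and~\eqref{bound} gives $h_1\le r-1$.

Therefore $h_2=0$, and the cohomology of $O(S')$ is an exterior algebra on $r-1$ generators of degree $-1$. So $O(S)\to O(S')$ is surjective on all cohomology, and so is $\beta_S$. By~\eqref{bound}, $\beta_S$ is an isomorphism.

We see that $\beta$ is an isomorphism at every geometric point, hence an isomorphism. Thus $\fA$ is concentrated in degree zero, and its unit identifies it with $H^0(O_\cZ)=O_\cM$. This proves that $\bar\cA=\Qcoh(\cM)$. From now on we view $\Phi$ as a functor to $\Qcoh(\cM)$.\qed

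\subsection{Degenerate objects}
Let $F$ be degenerate. By~\eqref{CPhi} and Lemma~\ref{Cauchy}, $\pi^!F$ is $\V$-invariant. Hence, over every field $\kappa$,
\begin{equation}\label{const}
F\text{ is constant on }\Ext^1(B(\dv),A)\text{ whenever }\epsilon(A,B)>2g.
\end{equation}
Every parabolic bundle has transversal line subbundles $A$ of every sufficiently negative degree, with any prescribed transversal restriction to $\dv$.

\begin{Proposition}\label{NoDeg}
If $\alpha$ is not unipotent, then every degenerate object is zero.
\end{Proposition}
\begin{proof}
Suppose that $\sum\res\alpha_i^+\notin\Z$. The twist is then non-integral on the group $\gm$ of automorphisms of the split extension. So the fiber of $F$ at this extension vanishes. By~\eqref{const}, all fibers of $F$ vanish.

Suppose that $\alpha^+-\alpha^-\notin\Z\,dz/z$ at some point $x$. Given $(L,\eta)$, choose very negative subbundles $A$ and $A'$ that are transversal to $\eta$, and to each other at $x$. The structures at $x$ transversal to both form a torsor over $(\kappa[z]/z^n)^\times$. On it, the trivializations of the twist given by $A$ and by $A'$ differ by the rank one connection attached to $\alpha^+-\alpha^-$, which is non-trivial. By~\eqref{const}, $F$ is constant in both trivializations. So it vanishes at $(L,\eta)$.
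\end{proof}

If $\alpha$ is not unipotent, then $\Nilp$ is the zero section by Lemma~\ref{Isom}(c). In this case $\IndCoh_{\Nilp}(\cM)=\Qcoh(\cM)$ by~\cite{AG}. So Theorems~\ref{MainTh} and~\ref{Langlands} are proved for such $\alpha$.

\section{The unipotent case}\label{UNIP}

Now let $\alpha$ be unipotent. The line bundles $\det L_{x_i}\otimes\det L_{x_1}^{-1}$ carry flat connections, so $\D_\alpha$ is the ring of differential operators on a line bundle.

\subsection{Compact objects}
We use two results of~\cite{DG}. The first is the contraction principle: for a $\gm$-equivariant module on a vector bundle, the direct image to the base is the $*$-restriction to the zero section. The second concerns a stack exhausted by quasi-compact open substacks $j:U\to\Bun$ whose complements are locally finite unions of contractive substacks. Its category of $\D$-modules is generated by compact objects, and these are the objects $j_!G_0$ with $G_0$ compact on $U$.

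The second result applies to $\Bun$. Indeed, a sufficiently unstable parabolic bundle is a direct sum of parabolic line bundles $A\oplus B$ with $\deg B\gg\deg A$. The stack of parabolic extensions of $B$ by $A$, with $A$ and $B$ varying, is a smooth chart that $\gm$ contracts onto this stratum.

In particular, $\RHom(G,-)$ has finite amplitude for compact $G\in\cA$. Compact objects of $\cU$ preserve compactness, because $(q,t)$ is smooth and $p$ is now proper.

\begin{Lemma}\label{Orth}
Let $F$ be degenerate. Then $\RHom(F,G)=0$ in the following cases:
\begin{enumerate}
\item[(a)] $G=N\otimes_RP$, where $P$ is a module of finite flat dimension;
\item[(b)] $G$ is compact.
\end{enumerate}
\end{Lemma}
\begin{proof}
For $\epsilon\ge4g+\deg\dv$, the stack $\mathcal P_\epsilon$ of transversal extensions with $\epsilon(A,B)=\epsilon$ is smooth over $\Bun$, and these stacks cover $\Bun$. Consider the objects that satisfy~\eqref{const} for all such $\epsilon$. This class is stable under truncations. So it suffices to treat objects $F$ of this class that lie in non-positive degrees.

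(a) Let $J$ be the convolution with $J_+$ at $x_1$; it is an equivalence. On the stacks $\mathcal P_\epsilon$ it is the direct image along the $\Aff^1$-bundle $\mathcal P_{\epsilon+1}\to\mathcal P_\epsilon$. Since $F$ is constant along the fibers, $J^kF$ stays in our class and lies in degrees at most $-k$.

On the other hand, $J^kG=N\otimes_R(P\otimes\eta_{x_1}^k)$ is bounded below uniformly in $k$. Since $\RHom(F,G)=\RHom(J^kF,J^kG)$, this complex vanishes.

(b) Write $G=j_!G_0$. By the contraction principle, there is $\epsilon_0$ such that the de Rham cohomology of $G$ on $\Ext^1(B(\dv),A)$ vanishes for $\epsilon(A,B)\ge\epsilon_0$. Take $\epsilon_0\ge4g+\deg\dv$, and let $Y^\circ\subset Y$ be the locus $k-2\deg Z\ge\epsilon_0$. On $Y^\circ$, the object $\pi^!F$ is $\V$-invariant, while the $*$-average of $\pi^!G$ is zero. Hence $\RHom_{Y^\circ}(\pi^!F,\pi^!G)=0$.

Fix a component of $\Bun$. For a quasi-compact open $U$ in it, let $\tilde U$ be the torsor $\prod\mu_i^\times/\gm$ over $U$. For $k\gg0$, the stack $Y^\circ\cap\pi^{-1}(U)$ is open in an affine bundle over $\tilde U$, with complement of fiberwise codimension at least $k/2-c$. So in any given degree, for $k\gg0$, it has the same $\Ext(F,G)$ as $\tilde U$.

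Choose a quasi-compact $U'$ containing $U$ and $\pi(Y^\circ)$. In the given degree, the restriction map from $\tilde U'$ to $\tilde U$ factors through $Y^\circ$, so it is zero. Passing to the limit over $U$, we see that $\RHom(F,G)$ vanishes on the whole torsor. By descent it vanishes on $\Bun$.
\end{proof}

By Theorem~\ref{MainTh}(a), for $G$ as in the lemma and any $G'\in\cA$ we have
\begin{equation}\label{ff}
\RHom(G',G)=\RHom(\Phi G',\Phi G).
\end{equation}
So $\Phi$ identifies the compact objects of $\cA$ with a thick subcategory $\cC\subset\Qcoh(\cM)$. It contains $O_\cM$ and is stable under tensor product with perfect complexes.

\subsection{Singular supports}
\begin{Lemma}
The objects of $\cC$ are bounded coherent complexes with singular support in $\Nilp$.
\end{Lemma}
\begin{proof}
The ring $R$ is Gorenstein, so injective $R$-modules $I$ have flat dimension at most $\dim R$. For compact $G$, \eqref{PhiN} and~\eqref{ff} give
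\[
\RHom_R(f^*\Phi G,I)=\RHom(G,N\otimes_RI).
\]
The right hand side is bounded uniformly in $I$ and commutes with direct sums of injective modules. The first property shows that $f^*\Phi G$ is bounded. Since $R$ is Noetherian, the second shows that its cohomology is finitely generated.

Replace $\alpha_1^\pm$ with $\alpha_1^\pm\pm s\,dz/z$. By the proof of Proposition~\ref{StackProp}, this includes $\cM$ in a flat family over $\Aff^1$. The family defines a cohomological operator of degree two on coherent complexes. By the formula for the obstruction in~\cite[Section~4.1]{AF}, the corresponding function on $\Sing(\cM)$ is the difference of the two eigenvalues of the endomorphism. Its zero locus is $\Nilp$. The operator acts nilpotently on $\Phi G$, because $\RHom(\Phi G,\Phi G)=\RHom(G,G)$ is bounded.
\end{proof}

\begin{Lemma}\label{NotPerf}
Suppose that a geometric point $\sigma$ has a nonzero nilpotent endomorphism. Then some object of $\cC$ is not perfect at $\sigma$.
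\end{Lemma}
\begin{proof}
Assume the contrary. For compact $G$, \eqref{ff} gives
\[
\RHom(G,F_\sigma)=\RHom_R(f^*\Phi G,R)\otimes_R\kappa(\chi),
\]
so this complex is bounded. The same then holds for compact objects defined over $\kappa$, since they lie in the thick subcategory generated by those defined over $\C$.

Take $A=O$, and let $\V_k$ be the bundle $\V$ over the Jacobian of line bundles $\cL$ of degree $k$ trivialized at $x_0$. It parameterizes the locus $Z=0$. Let $\rho$ be as in Lemma~\ref{Isom}(c). Let $F_k$ be the $!$-pullback of $F_\sigma[-k]$ to $\V_k$, tensored with the rank one connection on the Jacobian that corresponds to $\rho^{-1}$. Let $\hat F_k$ be its Fourier transform, and let $i$ be the zero section of $\V_k^\vee$. Consider the triangle
\[
R\Gamma_{DR}(i^!\hat F_k)\to R\Gamma_{DR}(\V_k^\vee,\hat F_k)\to R\Gamma_{DR}(\V_k^\vee-0,\hat F_k).
\]
In what follows we ignore shifts that do not depend on $k$.

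The first term is $R\Gamma_{DR}(\V_k,F_k)[-k]$. Since $JF_\sigma\simeq F_\sigma$, the complex $R\Gamma_{DR}(\V_k,F_k)$ does not depend on $k$. It equals $\RHom(G,F_\sigma)$, where $G$ is the $!$-image of a rank one connection on $\V_k$. This $G$ is compact, so the complex is bounded. Thus the first term lies in degrees at least $k-c$.

By the contraction principle, the second term is $R\Gamma_c(\V_k,F_k)[k]$. By Lemma~\ref{Estimate} it lies in degrees at most $c-k/2$. Hence the third term has no cohomology in degrees between $c-k/2$ and $k-c$.

On the other hand, by Lemma~\ref{Cauchy} and~\eqref{CPhi}, the restriction of $\hat F_k$ to $\V_k^\vee-0$ is the pullback of the $k$-th symmetric power of $\bM_\sigma\otimes\rho^{-1}$ from $X^{(k)}$. There is no further shift, since the $O$-module fiber of either one at a general $v$ is $R\Gamma_{DR}(F_k\otimes\exp v)$, taken along the fiber of $\V_k$. Put $H^\bullet:=H^\bullet_{DR}(X,\bM_\sigma\otimes\rho^{-1})$. The third term is then the cone of the first Chern class of the $\gm$-torsor $\V_k^\vee-0\to X^{(k)}$ acting on $(\Sym^kH^\bullet)[k]$.

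This class acts as the derivation induced by the class of a point, $H^0\to H^2$. We have $H^0=\Hom(\rho,\bM_\sigma)$ and $H^2=\Hom(\bM_\sigma,\rho)^\vee=(\kappa\nu)^\vee$, and the map is given by composition. It kills the inclusion $\iota:\rho\to\bM_\sigma$, because $\nu^2=0$. So for $0\ne h\in H^2$, the derivation kills all the monomials $\iota^{k-j}h^j$. Thus the third term has cohomology in every second degree from $-k$ to $k$. For large $k$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{MainTh}{\rm(b)} and~\ref{Langlands} for unipotent $\alpha$]
By Lemma~\ref{Isom}(c), the fibers of $\Nilp\to\cM$ are points or lines. So by the last two lemmas, the union of the singular supports of the objects of $\cC$ is exactly $\Nilp$.

We use Stevenson's theorem~\cite{St} (see also~\cite{LP}). Let $R'$ be the quotient of a smooth algebra by a regular sequence, and consider a thick subcategory of $D^b_{coh}(R')$ containing $R'$. Then it contains every complex whose singular support lies in the union of the singular supports of its objects. Hence $\cC$ generates $\IndCoh_{\Nilp}$ on every small affine chart of $\cM$.

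Let $K\in\IndCoh_{\Nilp}(\cM)$ be right orthogonal to $\cC$. Perfect complexes generate $\Qcoh(\cM)$ and preserve $\cC$. So the sheaf $\mathcal{H}\mathit{om}(C,K)$ vanishes for all $C\in\cC$. Therefore $K$ vanishes on each chart, and $K=0$. Thus $\cA=\mathrm{Ind}(\cC)=\IndCoh_{\Nilp}(\cM)$. This equivalence commutes with the compact objects of $\cU$, hence with all of $\cU$.

Finally, $\cM$ is isomorphic to the stack for $\alpha=0$. There the trivial connection with a constant parabolic structure has a nonzero nilpotent endomorphism. By Lemma~\ref{NotPerf}, $\Phi$ takes some compact object to a complex that is not perfect. So $\Phi:\cA\to\Qcoh(\cM)$ is not an equivalence.
\end{proof}

\end{document}
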